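\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\newcommand{\gon}{\operatorname{gon}}
\title[Multiplicities and zeros on closed surfaces]{Multiplicities and zeros of Dirac and Laplace\\ eigenfunctions on closed surfaces}
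\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that, for every metric on a closed spin surface of genus $\gamma$, the
$k$-th positive Dirac eigenvalue has quaternionic multiplicity at most
$\gamma+2k$ and its eigenspinors have at most $2\gamma+4k-3$ zeros. On the sphere
the first eigenvalue is quaternionically simple and its eigenspinors vanish
nowhere. Corresponding bounds hold in an arbitrary magnetic field. For the
Laplacian in genus $\gamma\ge2$, the same argument lowers Nadirashvili's
multiplicity bound $4\gamma+2k-1$ to $2\gamma+2k+1$, which S\'evennec had
obtained for $k=1$. The proof transfers to these problems the multiplier argument
behind the planar hot spots theorem.
\end{abstract}
\maketitle

\section{Introduction and statement}

Cheng \cite{Che76} discovered that on a closed surface the multiplicity of the
$k$-th positive Laplace eigenvalue is bounded in terms of $k$ and the genus
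$\gamma$ alone. In dimension three and higher no such bound exists \cite{CdV87}.
For orientable surfaces Besson \cite{Bes80} obtained $4\gamma+2k+1$, and
Nadirashvili \cite{Nad88} obtained $4\gamma+2k-1$ when $\gamma\ge2$. S\'evennec
\cite{Sev02} halved the coefficient of the genus for the first eigenvalue,
proving the bound $2\gamma+3$ when $\gamma\ge2$. For $k\ge2$ and $\gamma\ge2$,
Nadirashvili's bound is, to our knowledge, still the best one valid for all
metrics. All of these results rest on Courant's nodal domain theorem.

Dirac eigenspinors on a surface vanish only at isolated points, so they have no
nodal domains to count. As far as we know, it has remained open whether their
multiplicities, or their numbers of zeros, are bounded in terms of $k$ and
$\gamma$. The available estimates for an eigenvalue $\mu$ involve the quantity
$\mu^2\operatorname{Area}$; see \cite{FLPP01} for multiplicities and
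\cite{Amm09} for zeros. That quantity is unbounded in every conformal class,
already for the first eigenvalue \cite{AJ12}. For magnetic Schr\"odinger
operators on the sphere, which also lack nodal domains, the first multiplicity
can be arbitrarily large \cite{BCC98}. The question of which Dirac multiplicities
occur was taken up, in higher dimensions, in \cite{Dah05,Now16}. We show here that
Cheng's theorem does hold for the Dirac operator on surfaces, together with a
Courant-type bound on zeros. The same proof extends S\'evennec's bound to all
Laplace eigenvalues.

Throughout, $\Sigma$ is a closed connected oriented surface of genus $\gamma$
with a smooth Riemannian metric. It is thus a Riemann surface, with canonical
bundle $K$. Its \emph{gonality} $\gon(\Sigma)$ is the least degree of a
nonconstant meromorphic function. Dimensions are complex unless they are called
quaternionic, and $h^0$ is the dimension of a space of holomorphic sections. For
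an effective divisor $Z$, we write $H^0(Z)$ for the space of meromorphic
functions whose polar divisor is at most $Z$.

\begin{definition}\label{def:op}
Let $L$ be a holomorphic line bundle on $\Sigma$ with a smooth Hermitian metric,
and give $L'=K\otimes L^{-1}$ the induced metric. Set
\[
\Box_L=\db^*\db\quad\text{on sections of }L,\qquad
D_L=\sqrt2\,(\db+\db^*)\quad\text{on sections of }L\oplus(\overline K\otimes L),
\]
\[
n(L)=h^0(L)+h^0(L'),\qquad \chi(L)=h^0(L)-h^0(L')=\deg L+1-\gamma .
\]
The positive eigenvalues of $\Box_L$, repeated according to multiplicity, are
$\lambda_1\le\lambda_2\le\cdots$. The multiplicity of $\lambda_k$ is $m_k(L)$.
\end{definition}

Here $n(L)=\dim\ker D_L$. For $\lambda>0$ the map
$u\mapsto\psi_u=(u,\lambda^{-1/2}\db u)$ identifies the $\lambda$-eigenspace of
$\Box_L$ with the $\sqrt{2\lambda}$-eigenspace of $D_L$. So $m_k(L)$ is also the
multiplicity of the $k$-th positive eigenvalue of $D_L$. If $L$ is trivial with
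the constant metric, then $2\Box_L=-\Delta$. If $L$ is a square root of $K$ with
the induced metric, then $D_L$ is the Dirac operator of the corresponding spin
structure \cite{Hit74}. Every unitary connection on a line bundle over $\Sigma$
is the Chern connection of a holomorphic structure, so the general case is the
Dirac operator coupled to an arbitrary magnetic field.

\begin{theorem}\label{thm:A}
For every $L$ as in Definition~\ref{def:op} and every $k\ge1$,
\begin{equation}\label{eq:A1}
m_k(L)\le n(L)+2\gon(\Sigma)+2k-2 .
\end{equation}
Moreover,
\begin{equation}\label{eq:A2}
m_k(L)\le n(L)+\gamma+2k,
\end{equation}
unless $\gamma$ is odd and $\chi(L)=0$, in which case the right side is to be
increased by one.
\end{theorem}

\begin{theorem}\label{thm:B}
A nonzero eigenspinor for the $k$-th positive eigenvalue of $D_L$ has at most
$n(L)+\gamma+2k-2$ zeros, counted with their orders of vanishing.
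\end{theorem}

Since $n(L)\le\max(|\chi(L)|,\gamma+1)$, both theorems give bounds depending only
on $k$, $\gamma$ and $\deg L$. The eigenspaces of the spin Dirac operator are
quaternionic, and in the next statement eigenvalues are enumerated with
quaternionic multiplicity.

\begin{corollary}[Dirac operator]\label{cor:dirac}
Fix a spin structure $L$ on $\Sigma$ and put $h=h^0(L)$. The $k$-th positive
Dirac eigenvalue has quaternionic multiplicity at most
\[
\gon(\Sigma)+h+2k-2\ \le\ \gamma+2k,
\]
and each nonzero eigenspinor belonging to it has at most
$\gamma+2h+4k-4\le2\gamma+4k-3$ zeros. In particular, for every metric on the
sphere the first positive eigenvalue is quaternionically simple and its nonzero
eigenspinors have no zeros.
\end{corollary}

\begin{corollary}[Laplacian]\label{cor:laplace}
If $\gamma\ne1$, the $k$-th positive eigenvalue of the Laplacian on $\Sigma$ has
multiplicity at most
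\[
2\gamma+2k+1 .
\]
In every genus the multiplicity is at most $\gamma+2\gon(\Sigma)+2k-1$. In
particular it is at most $\gamma+2k+3$ for every metric in a hyperelliptic
conformal class.
\end{corollary}

\begin{remark}\label{rem:sharp}
For $k=1$, inequality \eqref{eq:A1} is sharp on the sphere in every degree. For
the round metric and a bundle of degree $\ell\ge-1$ with constant curvature, the
first positive eigenspace has dimension $\ell+3=n(L)+2$ \cite{WY76}. Lower
degrees follow on exchanging $L$ and $L'$. The multiplicity bound of
Corollary~\ref{cor:dirac} is also sharp for $k=1$ on the torus, for both kinds of
spin structure. On a flat torus $\R^2/\Lambda$ the positive eigenvalues are the
nonzero numbers $2\pi|\xi|$ with $\xi\in\Lambda^*+\delta$, where
$\delta\in\frac12\Lambda^*$ encodes the spin structure. For the square lattice
and $\delta=(\frac12,\frac12)$ there are four shortest vectors, so the
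quaternionic multiplicity is $2$, with $h=0$. For the hexagonal lattice and
$\delta=0$ there are six, so it is $3$, with $h=1$. The last example also shows
that the exception in \eqref{eq:A2} is needed.
\end{remark}

\subsection*{Strategy of the proof}
Let $u$ be an eigensection of $\Box_L$ with eigenvalue $\lambda=\lambda_k$. We
proceed in four steps.

\emph{1. Two energies with known null vectors.} The conjugate $w$ of
$\lambda^{-1/2}\db u$ is an eigensection of $\Box_{L'}$. The forms
$Q=\|\db\,\cdot\|^2-\lambda\|\cdot\|^2$ on $L$ and $Q'$ on $L'$ vanish at $u$ and
$w$. They are nonnegative once a total of $n(L)+2k-2$ orthogonality conditions is
imposed (Proposition~\ref{prop:dual}).

\emph{2. Multipliers from the reciprocal kernel.} On the sphere, the reciprocal
quotient of the Green kernel of $\db$ at a point $p$ is an increment
$b(z)-b(\zeta)$ of a function $b$ with a simple pole at $p$. In general we take
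for $b$ any meromorphic function. If $\psi_u$ vanishes at the poles, then $bu$
and $bw$ have finite energy (Lemma~\ref{lem:divide}).

\emph{3. A multiplier identity.} The two energies satisfy
\[
Q(bu)+Q'(bw)=\int_\Sigma|\db b|^2\,|\psi_u|^2=0
\]
(Proposition~\ref{prop:mult}).

\emph{4. Contradiction.} If the orthogonality conditions hold, both terms vanish
and $bu$ is another eigensection. This forces $b$ to be constant. Counting
conditions on $u$ for fixed $b$ gives \eqref{eq:A1}, and counting conditions on
$b$ for fixed $u$ gives Theorem~\ref{thm:B}.

\emph{Where the genus enters.} A nonconstant $b$ needs at least $\gon(\Sigma)$
poles, and each pole imposes two conditions on $u$. In even genus the
Brill--Noether bound on the gonality gives \eqref{eq:A2} at once. In odd genus it
gives one unit more. But then the admissible functions $b$ move in a family, and
a Chern number of that family removes the extra unit.

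\emph{Organization.} Section~\ref{sec:dual} contains the classical inputs and the
two variational principles. Section~\ref{sec:local} gives the estimates near
zeros, Section~\ref{sec:mult} the multiplier identity, and
Section~\ref{sec:odd} the argument in odd genus. The theorems and corollaries are
deduced in Section~\ref{sec:proof}.

\subsection*{Relation to previous work}
The four-step scheme comes from the proof of the planar hot spots theorem in
\cite{OAI}, as extended to corners by Pineda Montoya, Gallego Gonz\'alez, Porras
Barrera and R\'ua Mu\~noz \cite{PGPR26}. There a null vector of Rohleder's
divergence--curl form \cite{Roh21} is multiplied by the coordinates of a map
built from a reciprocal Green kernel. At a zero, the resulting nonnegative
energies add up to zero and produce too many eigenfunctions. For trivial $L$, our
form $Q'$ is the divergence--curl form of a closed surface. What we add is the
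pairing of $L$ with $L'$, which makes the identity valid without a boundary and
for every eigenvalue. No theorem of those papers is used below.

Meromorphic functions of low degree were used to bound the size of the first
Laplace eigenvalue by Yang and Yau \cite{YY80}, and in combination with
Brill--Noether theory by El Soufi and Ilias \cite{ESI84}. Cancelling a zero of a
solution against the pole of a meromorphic factor is a familiar way to construct
zero modes; see, for example, \cite{TKV19}. Topological obstructions to extremal
multiplicity appear, in different forms, in \cite{Bes80,Sev02}.

For the Laplacian, the values $2k+1$ on the sphere and $2k+4$ on the torus given
by \eqref{eq:A1} are those of \cite{Bes80,Nad88}, and on the sphere a better bound
is known for $k\ge2$ \cite{HHN99}. For $k=1$ we recover S\'evennec's bound, and
improve it only when $\gon(\Sigma)<\gamma/2+1$. Smaller bounds hold under
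curvature and injectivity radius assumptions \cite{LM24}. For real Laplace
eigenfunctions, Theorem~\ref{thm:B} is weaker than what Courant's theorem gives.
Recent work on plane domains includes \cite{CLZ26}, on the multiplicity of the
second Dirichlet eigenvalue, and \cite{Zha26}, on zeros of eigenspinors with
infinite mass boundary conditions.

\section{Classical inputs and the dual principle}\label{sec:dual}

\begin{lemma}[classical inputs]\label{lem:std}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
\item\label{it:spec} The operator $\Box_L$ has discrete spectrum and smooth
eigensections. Its form domain is the Sobolev space $H^1$ of sections of $L$, and
its kernel consists of the holomorphic sections.
\item\label{it:RR} $\dim H^0(Z)\ge\deg Z+1-\gamma$ for every effective divisor
$Z$. If $h^0(L)$ and $h^0(L')$ are both positive, then $n(L)\le\gamma+1$.
\item\label{it:BN} $\gon(\Sigma)\le\lfloor(\gamma+3)/2\rfloor$. If $\gamma$ is odd
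and $d=(\gamma+3)/2$, the line bundles of degree $d$ with $h^0\ge2$ form a closed
algebraic subset $W^1_d$ of $\operatorname{Pic}^d(\Sigma)$ of dimension at least
one.
\item\label{it:grauert} Let $C$ be a compact Riemann surface and $\cN$ a
holomorphic line bundle on $C\times\Sigma$. If the spaces of holomorphic sections
of $\cN|_{\{t\}\times\Sigma}$ have constant dimension, they form a holomorphic
vector bundle over $C$. Its holomorphic sections over an open set $U$ are the
holomorphic sections of $\cN$ over $U\times\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}[References]
Part~\ref{it:spec} is elliptic theory on a closed manifold. Part~\ref{it:RR}
consists of Riemann's inequality and of Clifford's theorem
$h^0(L)\le\frac12\deg L+1$, the latter applied to both $L$ and $L'$
\cite[Chapters~I and~III]{ACGH}. Part~\ref{it:BN} is the Brill--Noether existence
theorem \cite[Chapter~V, Theorem~1.1]{ACGH}, in which the Brill--Noether number is
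$2d-\gamma-2$. Part~\ref{it:grauert} is Grauert's theorem
\cite[Corollary~III.12.9]{Har77}.
\end{proof}

Let $z$ be a holomorphic coordinate in which the metric is $\rho|dz|^2$. Let $e$
be a holomorphic frame of $L$, and let $e'=dz\otimes e^{-1}$ be the corresponding
frame of $L'$. Put $\alpha=|e|^2$ and $\beta=|e'|^2$, so that
$\alpha\beta=|dz|^2=2/\rho$, where $|dz|^2$ now denotes the pointwise norm. For
$u=fe$,
\begin{equation}\label{eq:local}
|u|^2=\alpha|f|^2,\qquad |\db u|^2=\alpha^2\beta\,|f_{\bar z}|^2,\qquad
\Box_Lu=-\beta\,\partial_z(\alpha f_{\bar z})\,e .
\end{equation}
The formulas for $L'$ are obtained by exchanging $\alpha$ and $\beta$. For
$\Box_Lu=\lambda u$ with $\lambda>0$, define
\[
Ju=\lambda^{-1/2}\,\alpha\,\overline{f_{\bar z}}\;e' .
\]
This is a global section of $L'$, namely $\lambda^{-1/2}$ times the
$L^{-1}$-valued $(1,0)$-form $\langle\,\cdot\,,\db u\rangle$.

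\begin{lemma}\label{lem:J}
The map $J$ is an antilinear bijection from the $\lambda$-eigenspace of $\Box_L$
onto that of $\Box_{L'}$. If $u=fe$ and $w=Ju=ge'$, then
\begin{equation}\label{eq:system}
\alpha f_{\bar z}=\sqrt\lambda\,\bar g,\qquad
\beta g_{\bar z}=-\sqrt\lambda\,\bar f .
\end{equation}
Consequently, at every point,
\begin{equation}\label{eq:pointwise}
|\db u|^2=\lambda|w|^2,\qquad |\db w|^2=\lambda|u|^2,\qquad
|\psi_u|^2=|u|^2+|w|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first equation in \eqref{eq:system} is the definition of $g$. The second is
the complex conjugate of $\Box_Lu=\lambda u$, by \eqref{eq:local}. Together they
give
$-\alpha\,\partial_z(\beta g_{\bar z})=\sqrt\lambda\,\alpha\overline{f_{\bar z}}=\lambda g$,
which says that $\Box_{L'}w=\lambda w$. Let $J'$ be the same construction for
$L'$, with $(L')'=L$. The second equation says that $J'Ju=-u$. By symmetry
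$JJ'=-1$ as well, so $J$ is bijective. Substituting \eqref{eq:system} in
\eqref{eq:local} gives \eqref{eq:pointwise}.
\end{proof}

Fix from now on $\lambda=\lambda_k$. All our bounds increase with $k$, so we may
take $k$ to be the smallest index with $\lambda_k=\lambda$. Let $V$ be the
$\lambda$-eigenspace of $\Box_L$. Let $W$ and $W'$ be the sums of the eigenspaces
of $\Box_L$ and $\Box_{L'}$ with eigenvalues in $[0,\lambda)$, and let $P$ and
$P'$ be the $L^2$-orthogonal projections onto them. By Lemma~\ref{lem:J} the two
operators have the same positive spectrum, with multiplicities. Hence
\begin{equation}\label{eq:aa}
\begin{gathered}
a:=\dim W=h^0(L)+k-1,\qquad a':=\dim W'=h^0(L')+k-1,\\
a+a'=n(L)+2k-2,\qquad a-a'=\chi(L).
\end{gathered}
\end{equation}
For $H^1$ sections $\phi$ of $L$ and $\phi'$ of $L'$, put
\[
Q(\phi)=\int_\Sigma\big(|\db\phi|^2-\lambda|\phi|^2\big),\qquad
Q'(\phi')=\int_\Sigma\big(|\db\phi'|^2-\lambda|\phi'|^2\big).
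\]

\begin{proposition}[dual principle]\label{prop:dual}
If $P\phi=0$ and $P'\phi'=0$, then $Q(\phi)+Q'(\phi')\ge0$. Equality holds only
if $\phi\in V$ and $\phi'\in JV$.
\end{proposition}

\begin{proof}
Expand $\phi$ in eigensections of $\Box_L$. Only eigenvalues at least $\lambda$
occur, so $Q(\phi)\ge0$, with equality only for $\phi\in V$. The same reasoning
applies to $\phi'$.
\end{proof}

\section{Estimates near the zeros}\label{sec:local}

For an effective divisor $Z$, let $V(Z)$ be the subspace of those $u\in V$ for
which $\psi_u$ vanishes to order at least $Z(p)$ at every point $p$. In a
coordinate centred at $p$, this means that $f$ and $g$ are $O(|z|^{Z(p)})$. A
general smooth function with this property need not be continuous after division
by $z^{Z(p)}$. Solutions of \eqref{eq:system} behave better.

\begin{lemma}[division]\label{lem:divide}
Let $(f,g)$ be a smooth solution of \eqref{eq:system} near $z=0$ with
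$f,g=O(|z|^\ell)$, where $\ell\ge0$ is an integer. Then $F=f/z^\ell$ and
$G=g/z^\ell$ extend to Lipschitz functions near $0$, and $f,g=O(|z|^{\ell+1})$
exactly when $F(0)=G(0)=0$. Consequently $V(Z+p)$ has codimension at most two in
$V(Z)$, and
\begin{equation}\label{eq:codim}
\dim V(Z)\ge\dim V-2\deg Z .
\end{equation}
\end{lemma}

\begin{proof}
Write $f=f_\ell+R$, where $f_\ell$ is the homogeneous Taylor polynomial of degree
$\ell$, $R=O(|z|^{\ell+1})$ and $\nabla R=O(|z|^\ell)$. By \eqref{eq:system},
$f_{\bar z}=O(|z|^\ell)$. Thus $\partial_{\bar z}f_\ell$, which is homogeneous of
degree $\ell-1$, vanishes. So $f_\ell=cz^\ell$, and $F=c+R/z^\ell$ is continuous
at $0$ and has bounded gradient elsewhere. The argument for $g$ is identical, and
the criterion for higher vanishing follows.

The numbers $F(0)$ and $\overline{G(0)}$ depend complex linearly on $u\in V(Z)$.
This gives the codimension bound, and \eqref{eq:codim} follows by induction.
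\end{proof}

The next lemma is needed only in Section~\ref{sec:odd}, where zeros are allowed
to collide.

\begin{lemma}[continuity of division]\label{lem:cont}
Let $u_j\to u$ in $V$, with local components $(f_j,g_j)$ and $(f,g)$ on a
coordinate disk. Let $\sigma_j$ be holomorphic functions on that disk, converging
locally uniformly to $\sigma\not\equiv0$. If $f_j/\sigma_j$ and $g_j/\sigma_j$ are
locally bounded for each $j$, then $f/\sigma$ and $g/\sigma$ extend continuously,
and
\[
f_j/\sigma_j\to f/\sigma,\qquad g_j/\sigma_j\to g/\sigma
\quad\text{locally uniformly.}
\]
\end{lemma}

\begin{proof}
Since $V$ is finite dimensional, $f_j\to f$ and $g_j\to g$ locally uniformly. It
therefore suffices to work near a zero of $\sigma$, which we place at $z=0$. By
Lemma~\ref{lem:divide}, $F_j=f_j/\sigma_j$ and $G_j=g_j/\sigma_j$ are locally
Lipschitz. By \eqref{eq:system}, almost everywhere on a fixed neighbourhood of
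$0$,
\[
|\partial_{\bar z}F_j|\le M|G_j|,\qquad |\partial_{\bar z}G_j|\le M|F_j|,
\]
with $M$ independent of $j$. Choose a closed disk $\Delta=\{|z|\le r\}$ in this
neighbourhood, with $4rM\le\frac12$ and containing no other zero of $\sigma$.
Norms in this proof are supremum norms on $\Delta$. The Cauchy transform
\[
T\varphi(z)=\frac1\pi\int_\Delta\frac{\varphi(\zeta)}{z-\zeta}\,dA(\zeta)
\]
satisfies $\|T\varphi\|\le2r\|\varphi\|$. It maps bounded sets of functions to
equicontinuous families, because translation is continuous in $L^1$. The function
$F_j-T\partial_{\bar z}F_j$ is holomorphic inside $\Delta$ and continuous on
$\Delta$, so the maximum principle gives
\[
\|F_j\|\le\max_{|z|=r}|F_j|+4rM\|G_j\| .
\]
The same estimate holds with $F_j$ and $G_j$ exchanged. On $|z|=r$ both sequences
converge uniformly. Adding the two estimates therefore shows that
$\|F_j\|+\|G_j\|$ is bounded for large $j$.

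It follows that the functions $T\partial_{\bar z}F_j$ are equicontinuous and that
the holomorphic functions $F_j-T\partial_{\bar z}F_j$ are uniformly bounded.
Hence $(F_j)$ is precompact in the uniform norm on $\{|z|\le r/2\}$. Every limit
equals $f/\sigma$ away from $0$. This proves the claim for $f$, and the claim for
$g$ follows in the same way.
\end{proof}

\section{The reciprocal kernel and the multiplier identity}\label{sec:mult}

We first explain the choice of multipliers. The Green kernel of
$\partial_{\bar z}$ in the plane is $\mathsf k(z,\zeta)=1/(\pi(z-\zeta))$. Its
reciprocal quotient at $p$ is
\[
\frac{\mathsf k(z,p)\,\mathsf k(p,\zeta)}{\mathsf k(z,\zeta)}=b(z)-b(\zeta),
\qquad b(z)=\frac1{\pi(z-p)} .
\]
The squared modulus of the quotient is thus a squared distance, as is the
quotient of Green kernels in \cite{OAI,PGPR26}. Here the embedding is explicit: it
is the meromorphic function $b$ with one pole. On a surface of positive genus no
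such function exists, and we use meromorphic functions with several poles.

\begin{proposition}[multiplier identity]\label{prop:mult}
Let $u\in V$ and $w=Ju$. Let $b$ be a complex function, smooth outside a finite
set, such that $bu$ and $bw$ extend to Lipschitz sections. Then
\begin{equation}\label{eq:mult}
Q(bu)+Q'(bw)=\int_\Sigma|\db b|^2\,\big(|u|^2+|w|^2\big).
\end{equation}
In particular, $Q(bu)+Q'(bw)=0$ whenever $u\in V(Z)$ and $b\in H^0(Z)$.
\end{proposition}

\begin{proof}
Outside the finite set, \eqref{eq:local}, \eqref{eq:system} and
\eqref{eq:pointwise} give
\begin{align*}
|\db(bu)|^2&=|\db b|^2|u|^2+\lambda|b|^2|w|^2
+2\alpha\beta\sqrt\lambda\,\operatorname{Re}\big(\bar b\,b_{\bar z}\,fg\big),\\
|\db(bw)|^2&=|\db b|^2|w|^2+\lambda|b|^2|u|^2
-2\alpha\beta\sqrt\lambda\,\operatorname{Re}\big(\bar b\,b_{\bar z}\,fg\big).
\end{align*}
The mixed terms cancel in the sum. Subtracting $\lambda|b|^2(|u|^2+|w|^2)$ and
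integrating gives \eqref{eq:mult}. If $u\in V(Z)$ and $b\in H^0(Z)$, then $bu$
and $bw$ are Lipschitz by Lemma~\ref{lem:divide}, and $\db b=0$ away from the
poles.
\end{proof}

For $u\in V(Z)$ and $b\in H^0(Z)$, define
\[
\Phi(u,b)=\big(P(bu),\,P'(b\,Ju)\big)\in W\oplus W' .
\]
Both components are linear in $b$. They vanish when $b$ is constant, since
$V\perp W$ and $JV\perp W'$. The first component is linear in $u$, and the second
is antilinear in $u$.

\begin{proposition}\label{prop:inj}
If $0\ne u\in V(Z)$ and $b\in H^0(Z)$ is not constant, then $\Phi(u,b)\ne0$.
\end{proposition}

\begin{proof}
Suppose that $\Phi(u,b)=0$. Propositions~\ref{prop:dual} and~\ref{prop:mult} give
$bu\in V$. Away from the poles, $b$ is holomorphic and \eqref{eq:local} gives
\[
0=(\Box_L-\lambda)(bu)=b\,(\Box_L-\lambda)u-\alpha\beta\,b_zf_{\bar z}\,e
=-\alpha\beta\,b_zf_{\bar z}\,e .
\]
The differential of $b$ has only finitely many zeros. Hence $\db u=0$ outside a
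finite set, and therefore everywhere. Then $\lambda u=\Box_Lu=0$, which is
impossible.
\end{proof}

Write $\overline{W'}$ for the conjugate vector space of $W'$. For fixed
nonconstant $b$, the map $u\mapsto\Phi(u,b)$ is thus a complex linear injection of
$V(Z)$ into $W\oplus\overline{W'}$. In particular,
\begin{equation}\label{eq:VZ}
\dim V(Z)\le a+a'\qquad\text{whenever }\dim H^0(Z)\ge2 .
\end{equation}

\section{A family of multipliers in odd genus}\label{sec:odd}

In this section $\gamma$ is odd and $\gon(\Sigma)=d=(\gamma+3)/2$. The degree of
a continuous complex vector bundle over a compact Riemann surface is its first
Chern number. It is additive in exact sequences and changes sign under
conjugation. A constant map has degree zero.

Let $C$ be a compact connected Riemann surface and let
$p_1,\ldots,p_d:C\to\Sigma$ be holomorphic maps. For $0\le i\le d$ put
$Z_i(t)=p_1(t)+\cdots+p_i(t)$. Let $\cN_i$ be the line bundle on $C\times\Sigma$
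associated with the sum of the graphs of $p_1,\ldots,p_i$, and let $\sigma_i$ be
its canonical section. Then $\sigma_i(t,\cdot)$ has divisor $Z_i(t)$, and
multiplication by $\sigma_d(t,\cdot)$ identifies $H^0(Z_d(t))$ with the
holomorphic sections of $\cN_d$ over $\{t\}\times\Sigma$.

\begin{lemma}\label{lem:family}
One can choose $C$ and $p_1,\ldots,p_d$ so that $\dim H^0(Z_d(t))=2$ for all $t$,
and so that the lines $\cB_t=H^0(Z_d(t))/\C$ form a line bundle $\cB$ with
\[
\deg\cB=x:=\sum_{i=1}^d\deg p_i>0 .
\]
\end{lemma}

\begin{proof}
Fix $o\in\Sigma$ and set
\[
Y=\{(y_2,\ldots,y_d)\in\Sigma^{d-1}:\ \dim H^0(o+y_2+\cdots+y_d)\ge2\}.
\]
This is the preimage of $W^1_d$ under a morphism, so it is a closed algebraic
set. It maps onto $W^1_d$, because a line bundle with two independent sections
has a nonzero section vanishing at $o$. By Lemma~\ref{lem:std}\ref{it:BN}, $Y$
contains an irreducible curve. Let $C$ be its normalization, let
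$p_2,\ldots,p_d$ be the coordinate maps, and let $p_1\equiv o$. Some $p_i$ is
nonconstant, so $x>0$.

The divisor $Z_d(t)-o$ is effective of degree less than $\gon(\Sigma)$, so
$H^0(Z_d(t)-o)=\C$. This space is the kernel of evaluation at $o$,
\[
H^0(Z_d(t))\longrightarrow(\cN_d)_{(t,o)} .
\]
Therefore $\dim H^0(Z_d(t))=2$. By Lemma~\ref{lem:std}\ref{it:grauert} these
spaces form a vector bundle, and evaluation identifies its quotient $\cB$ with
$\cN_d|_{C\times\{o\}}=\bigotimes_ip_i^*\cO(o)$. The degree of this bundle is
$x$.
\end{proof}

\begin{proposition}\label{prop:odd}
If $\dim V=2d+a+a'$, then $\chi(L)=0$.
\end{proposition}

\begin{proof}
Take the family of Lemma~\ref{lem:family} and put $V_i(t)=V(Z_i(t))$. By
Lemma~\ref{lem:divide}, each of the $d$ inclusions in
\[
V=V_0(t)\supset V_1(t)\supset\cdots\supset V_d(t)
\]
has codimension at most two. By \eqref{eq:VZ}, $\dim V_d(t)\le a+a'$. The
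hypothesis therefore forces every codimension to equal two, and
$\dim V_d(t)=a+a'$, for all $t$. We show that $V_d$ is a vector bundle and compute
its degree in two ways.

\emph{First computation.} Let $M_i$ be the pullback of $\cN_{i-1}^{-1}$ under
$t\mapsto(t,p_i(t))$. For $u\in V_{i-1}(t)$, evaluate the continuous sections
$u/\sigma_{i-1}(t,\cdot)$ and $Ju/\sigma_{i-1}(t,\cdot)$ at $p_i(t)$. This defines
a fibrewise complex linear map
\[
\varepsilon_i:V_{i-1}\longrightarrow
(p_i^*L\otimes M_i)\oplus\overline{(p_i^*L'\otimes M_i)} .
\]
Its kernel is $V_i$ by Lemma~\ref{lem:divide}, so it is onto in every fibre. It is
continuous by Lemma~\ref{lem:cont}. Starting from the trivial bundle $V_0$,
induction shows that each $V_i$ is a continuous subbundle of $C\times V$. The
contributions of $M_i$ to the degree of the target cancel, and
$\deg L-\deg L'=2\chi(L)$. Hence
$\deg V_{i-1}-\deg V_i=2\chi(L)\deg p_i$, and summation gives
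\begin{equation}\label{eq:deg1}
\deg V_d=-2\chi(L)\,x .
\end{equation}

\emph{Second computation.} For $u\in V_d(t)$, the map $b\mapsto\Phi(u,b)$ is
linear on $\cB_t$. This yields a fibrewise complex linear map
\[
V_d\longrightarrow(\cB^*\otimes W)\oplus\overline{(\cB^*\otimes W')} .
\]
To see that it is continuous, represent a local frame of $\cB$ by
$b_t=s(t,\cdot)/\sigma_d(t,\cdot)$, with $s$ a holomorphic section of $\cN_d$.
Then $b_tu=s\,(u/\sigma_d)$ and $b_tJu=s\,(Ju/\sigma_d)$ depend continuously on
$(t,u)\in V_d$ in the uniform norm, by Lemma~\ref{lem:cont}. The map is injective
in every fibre by Proposition~\ref{prop:inj}, and both bundles have rank $a+a'$.
It is therefore an isomorphism. By \eqref{eq:aa} and Lemma~\ref{lem:family},
\begin{equation}\label{eq:deg2}
\deg V_d=-(a-a')\deg\cB=-\chi(L)\,x .
\end{equation}
Since $x>0$, equations \eqref{eq:deg1} and \eqref{eq:deg2} give $\chi(L)=0$.
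\end{proof}

\section{Proofs of Theorems A and B}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $Z$ be the polar divisor of a meromorphic function of degree $\gon(\Sigma)$.
By \eqref{eq:codim}, \eqref{eq:VZ} and \eqref{eq:aa},
\[
m_k(L)-2\gon(\Sigma)\le\dim V(Z)\le a+a'=n(L)+2k-2 .
\]
This is \eqref{eq:A1}. If $2\gon(\Sigma)\le\gamma+2$, then \eqref{eq:A2} follows.
By Lemma~\ref{lem:std}\ref{it:BN}, the only other possibility is that $\gamma$ is
odd and $2\gon(\Sigma)=\gamma+3$. Then \eqref{eq:A1} reads
$m_k(L)\le n(L)+\gamma+2k+1$, and Proposition~\ref{prop:odd} excludes equality
unless $\chi(L)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The eigenspinor is $\psi_u$ for some $0\ne u\in V$. Let $Z$ be any effective
divisor with $u\in V(Z)$. By Proposition~\ref{prop:inj}, the kernel of the linear
map $\Phi(u,\cdot):H^0(Z)\to W\oplus W'$ consists of the constants.
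Lemma~\ref{lem:std}\ref{it:RR} then gives
\[
\deg Z+1-\gamma\le\dim H^0(Z)\le1+a+a' ,
\]
that is, $\deg Z\le n(L)+\gamma+2k-2$. Since $Z$ was arbitrary, the zeros of
$\psi_u$ are finite in number and of finite order, and the sum of their orders
satisfies this bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dirac}]
For a spin structure, $L'=L$ as Hermitian holomorphic bundles, and $n(L)=2h$. By
the proof of Lemma~\ref{lem:J}, $J$ is an antilinear map with $J^2=-1$ on each
positive eigenspace. This is the quaternionic structure. The $k$-th positive
Dirac eigenvalue in the quaternionic enumeration is therefore
$\sqrt{2\lambda_{2k-1}}$, and its quaternionic multiplicity is
$\frac12m_{2k-1}(L)$. Apply \eqref{eq:A1} and Theorem~\ref{thm:B} with $2k-1$ in
place of $k$. By Lemma~\ref{lem:std}, $2h\le\gamma+1$ and
$2\gon(\Sigma)\le\gamma+3$, which gives the bounds in terms of $\gamma$. On the
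sphere $h=0$ and $\gon(\Sigma)=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:laplace}]
For the trivial bundle, $n(L)=\gamma+1$ and $\chi(L)=1-\gamma$. The complex
eigenspaces of the Laplacian are the complexifications of the real ones. Thus
\eqref{eq:A2} gives the first bound when $\gamma\ne1$, and \eqref{eq:A1} gives the
second. A hyperelliptic surface has gonality two.
\end{proof}

\section{Concluding remarks}

Theorems~\ref{thm:A} and~\ref{thm:B} give an affirmative answer to the question of
topological bounds for Dirac multiplicities and zeros on closed surfaces. The
multiplicity bound is attained by the first eigenvalue in the cases of
Remark~\ref{rem:sharp}. We do not claim that the constants are optimal for
$k\ge2$ or in higher genus. In particular, the problem of Colin de Verdi\`ere
\cite{CdV87}, whether the first Laplace multiplicity grows only like
$\sqrt\gamma$, is not resolved here.

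The nodal bounds of \cite{Bes80,Nad88,Sev02} also cover nonorientable surfaces
and arbitrary Schr\"odinger operators. Our argument needs a complex structure.
For $-\Delta+U$ with $U$ smooth, it applies to an eigenvalue $E>\max U$: the form
$\int(|\nabla\phi|^2-(E-U)\phi^2)$ is the form of $-\Delta-1$ for the metric
multiplied by $E-U$, so index and multiplicity are those of a Laplacian. When
$E-U$ changes sign, the dual energy $Q'$ is no longer available, and the method
gives no information.

\end{document}
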